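\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cov}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\begin{document}

\title[Translation invariance for planar Euclidean fields]
{A translation invariance result for\\ Euclidean field theories in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gibbs measures of the $P(\phi)_2$ Euclidean field theory, for a field with any number of components and any polynomial of degree at least four with positive leading part. We prove that all of them are translation invariant, for all coupling constants and with no growth condition at infinity. In particular, the $\Phi^4_2$ model has no interface states. The proof is a Liouville type argument for the logarithmic derivative of the measure along translations, which we localize with a nonlocal operator of finite range. It gives a finite volume estimate that is uniform in the boundary condition.
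\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper is about the probability measures on fields $\phi:\R^2\to\R^n$ which are formally given by
\begin{equation}\label{FORMAL}
\exp\Big(-\int_{\R^2}\tfrac12|\nabla\phi|^2+\tfrac12|\phi|^2+\wick{P(\phi)}\,dx\Big)\,d\phi .
\end{equation}
Here $n\ge1$, the colons denote Wick ordering, and $P$ is a real polynomial on $\R^n$ such that
\begin{equation}\label{ASS}
\begin{gathered}
\mbox{$P$ has degree $2p\ge4$, and its homogeneous part}\\
\mbox{of degree $2p$ is positive outside the origin.}
\end{gathered}
\end{equation}
No symmetry or smallness is required. The mass is normalized to $1$ by scaling.

These are the $P(\phi)_2$ models of constructive quantum field theory, see \cite{GJ,Simon}. When $n=1$ and $P$ is even and quartic, one obtains the $\Phi^4_2$ model. Its energy is the Allen--Cahn functional, and it has more than one phase at low temperature \cite{GJS}.
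\medskip

Let us recall the meaning of \eqref{FORMAL}. All measures are defined on $\mathcal D'(\R^2;\R^n)$. For an open set $O$, the $\sigma$-field $\F(O)$ is generated by the variables $\langle\phi,f\rangle$ with $f\in C_c^\infty(O;\R^n)$. We write $B_r(x)$ for open discs, and $B_r=B_r(0)$. The free field $\mu_0$ is the centered Gaussian measure with independent components of covariance $\Cov:=(1-\Delta)^{-1}$, and Wick products always refer to $\mu_0$. Fix an even mollifier $\rho\in C^\infty_c(B_1)$, let $\rho_\eps:=\eps^{-2}\rho(\cdot/\eps)$ and $\phi_\eps:=\rho_\eps*\phi$ for $0<\eps<1$, and set
$$U_{L,\eps}(\phi):=\int_{B_L}\wick{P(\phi_\eps)}\,dx .$$
By Nelson's estimate (see \cite[Chapter V]{Simon} or \cite[Chapter 8]{GJ}), there is a function $U_L$ such that, as $\eps\to0$,
\begin{equation}\label{NELSON}
U_{L,\eps}\to U_L\quad\mbox{and}\quad e^{-U_{L,\eps}}\to e^{-U_L}\quad\mbox{in $L^q(\mu_0)$, for all $q<\infty$.}
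\end{equation}
The usual proof covers every $n$, since \eqref{ASS} gives the required lower bound $\wick{P(\phi_\eps)}\ge-C(1+|\log\eps|)^p$.

A probability measure $\mu$ is \emph{Gibbs in $B_L$} if
\begin{equation}\label{DLR}
\mu=g\,e^{-U_L}\mu_0\quad\mbox{on }\F(B_L),
\end{equation}
where $g\ge0$ depends only on the field outside $B_L$. By this we mean that, up to $\mu_0$-null sets, $g$ is $\F(O)$-measurable for every open $O\supset\R^2\setminus B_L$. The function $g$ encodes an arbitrary boundary condition. A \emph{Gibbs measure} is a measure which is Gibbs in every $B_L$. This is the form of the Dobrushin--Lanford--Ruelle equations that goes back to Guerra, Rosen and Simon \cite{GRS}.
\medskip

Our subject is the following question, in which $\tau_a\phi:=\phi(\cdot+a)$.

\begin{ques}\label{Q}
Is every Gibbs measure of a $P(\phi)_2$ model invariant under all the translations $\tau_a$, $a\in\R^2$?
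\end{ques}

At the level of the energy the symmetry is broken: the Euler--Lagrange equation has layer solutions and, for systems, minimizing triple junctions \cite{BGS}. Question~\ref{Q} asks whether any such structure survives the fluctuations.

On lattices the question has a long history. The three-dimensional Ising model has interface states \cite{Dob}. The planar nearest neighbor Ising model has none, by the theorem of Aizenman \cite{Aiz} and Higuchi \cite{Hig}. See \cite{CV} for a finite volume version, \cite{CDIV} for the Potts model, and \cite{DS} for the general problem at low temperature. For planar systems of particles in the continuum, translation invariance was predicted by Mermin \cite{Mer} and proved by Fr\"ohlich and Pfister \cite{FP}, and by Richthammer \cite{Ric} for singular and hard-core potentials. Lebl\'e \cite{Leb} treated the one-component plasma.

For $P(\phi)_2$ models, a positive answer follows whenever the state is unique. Uniqueness is known, within suitable classes of measures, at weak coupling \cite{AHZ} and for the quartic model in a nonzero external field \cite{Gie}. It is also known for the invariant measure of the $\Phi^4_2$ dynamics above the critical temperature \cite{BDW}. When several phases coexist, particular invariant states have been constructed \cite{FS,Imb}, but this does not exclude other Gibbs measures. To our knowledge, Question~\ref{Q} has remained open in that regime, already for $\Phi^4_2$.

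Neither of the two classical methods applies directly. The lattice proofs use percolation and correlation inequalities, and the latter are not available for general $P$ and $n$. The proofs for particles deform the configuration by a diffeomorphism which is a translation in a large disc and the identity far away. Such a diffeomorphism maps the free field to a \emph{singular} measure, however slowly it varies.
\medskip

We give a complete answer to Question~\ref{Q}.

\begin{thm}\label{MAIN}
Let $n\ge1$ and let $P$ satisfy \eqref{ASS}. Then every Gibbs measure is translation invariant.
\end{thm}

Theorem~\ref{MAIN} is a consequence of the following estimate in finite volume.

\begin{thm}\label{QUANT}
Let $P$ satisfy \eqref{ASS}. There is a constant $C$, depending only on $P$, with the following property. Let $r\ge1$, $L\ge1024\,r$, and let $\mu$ be Gibbs in $B_L$. Then
\begin{equation}\label{TV}
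\big|\mu(\tau_a^{-1}E)-\mu(E)\big|\le\frac{C\,|a|}{\sqrt{\log(L/r)}}
\end{equation}
for every $E\in\F(B_r)$ and every $a\in\R^2$ with $|a|\le r$.
\end{thm}

The cutoff argument in the proof parallels the work of Hamel, Ros-Oton, Sire and Valdinoci \cite{HRSV} on De Giorgi's conjecture for nonlocal equations in the plane, which builds on \cite{BCN,AC}. There, a derivative of the solution is divided by a positive solution of the linearized equation. An algebraic identity and a cutoff at scale $R$ bound the energy of the quotient by $CR^{-2}R^2$. Since the error is carried by an annulus which escapes to infinity, the energy then has to vanish.

Here the positive solution is the Gibbs density, and the quotient is its logarithmic derivative along a localized translation. Its variance is again bounded by $CR^{-2}R^2$, and quotients attached to distant annuli are orthogonal. In statistical mechanics, this use of the variance is a form of Bogoliubov's inequality, as in \cite{Mer}. Area preserving localized translations appear in \cite{Leb}.

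The new ingredient is the way in which the translation is localized. We add to the transport operator $b\cdot\nabla$ a nonlocal correction of order zero and finite range, see \eqref{DEFA}. This correction removes the singular part of the variation of the free field, and it is as small as $\nabla b$.

We also need local bounds which do not depend on the boundary condition. They are proved by known methods of stochastic quantization: the decomposition of Da Prato and Debussche \cite{DPD}, energy estimates as in \cite{MW,GH}, and the damping effect of the nonlinearity, as in \cite{MoW}.

\begin{rema}
Some assumption such as $2p\ge4$ is needed. For $P=0$, the law of $\phi+e^{x_1}$ under $\mu_0$ is a Gibbs measure which is not invariant.
\end{rema}

\begin{rema}
We do not count the pure phases. For $\Phi^4_2$, Theorem~\ref{MAIN} reduces the statement that there are at most two of them to the classification of the invariant states, which we do not address. We also make no claim about rotations, or about the optimality of the rate in \eqref{TV}.
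\end{rema}

Section~\ref{PF} contains the proof of Theorems~\ref{MAIN} and~\ref{QUANT}, apart from the local bounds, which are established in Section~\ref{BOUNDS}. In Section~\ref{EXT} we compare \eqref{DLR} with the other usual definition of a Gibbs measure, and we show that ergodic Gibbs measures are pure.

\section{Proof of Theorems \ref{MAIN} and \ref{QUANT}}\label{PF}

We first reduce to smooth densities. Fix $L$, and let
$$G(\phi)=\mathsf g\big(\langle\phi,f_1\rangle,\dots,\langle\phi,f_m\rangle\big),\qquad f_j\in C^\infty_c(\{|x|>L-1\};\R^n),$$
where $\mathsf g$ is bounded together with all its derivatives. Let $\nu_\eps$ be the probability measure proportional to $e^{-U_{L,\eps}-G}\mu_0$. We denote by $\E_\eps$ and $\E_0$ the expectations under $\nu_\eps$ and $\mu_0$.

The function $g$ in \eqref{DLR} is $\F(\{|x|>L-1\})$-measurable, so it is a limit in $L^1(e^{-U_L}\mu_0)$ of functions $e^{-G}$ of this type. By \eqref{NELSON}, $\nu_\eps$ converges in total variation to the normalization of $e^{-U_L-G}\mu_0$. It is therefore enough to prove \eqref{TV} for $\nu_\eps$ in the limit $\eps\to0$, with a constant independent of $G$.
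\medskip

We shall use a scale $R\ge1$, and operators whose symbols vary slowly at that scale. We write $T\in\Psi^m$ if $T$ is a scalar pseudodifferential operator whose symbol satisfies
$$|\partial_x^\alpha\partial_\xi^\beta t(x,\xi)|\le C_{\alpha\beta}\,R^{-|\alpha|}(1+|\xi|)^{m-|\beta|},$$
with constants independent of $R$, $\eps$, $L$ and $G$. After the change of variables $x=Ry$, this is the semiclassical calculus with parameter $1/R$. We need three standard facts, see \cite[Chapter 9]{Zw} and \cite[Chapter VI]{St}.
\begin{itemize}
\item[(P1)] The class $\Psi^m$ is stable under transposition, $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$, and $[\Psi^m,\Psi^{m'}]\subset R^{-1}\Psi^{m+m'-1}$.
\item[(P2)] Operators in $\Psi^0$ are uniformly bounded on $H^1(\R^2)$ and on $L^q(\R^2)$, $1<q<\infty$.
\item[(P3)] The kernel of an operator in $\Psi^{-2}$ is bounded by $C\log(2+|x-y|^{-1})$.
\end{itemize}
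We identify a function with the operator of convolution by it. Thus $\rho_\eps\in\Psi^0$, uniformly in $\eps$, and $\Cov\in\Psi^{-2}$. An operator has \emph{range at most $\ell$} if its kernel vanishes for $|x-y|>\ell$.

A \emph{monomial} is a functional
$$W[w;T_1,\dots,T_k](\phi):=\int_{\R^2} w(x)\,\wick{(T_1\phi^{c_1})(x)\cdots(T_k\phi^{c_k})(x)}\,dx,\qquad 0\le k\le2p.$$
Here $w$ is bounded and compactly supported, the $\phi^{c_i}$ are components of $\phi$, and each $T_i$ has a real $C^\infty$ kernel and range at most $3$. The indices $c_i$ will be omitted. The Wick product is a polynomial in its $k$ factors, so $W$ is defined for every $\phi$. We shall prove the following bound in Section~\ref{BOUNDS}.

\begin{prop}\label{LOCAL}
Let $|x_0|\le L-10$. For each $\eps$, let $W_\eps$ be a monomial with $w\in C^1_c(B_1(x_0))$, $\|w\|_{C^1}\le1$ and $T_i\in\Psi^0$. Then
$$\limsup_{\eps\to0}\big|\E_\eps W_\eps\big|\le C,$$
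where $C$ depends only on $P$ and on the symbol bounds of the $T_i$. In particular, it is independent of $x_0$, $L$ and $G$.
\end{prop}

Now we construct the localized translation. Let $256\le R\le L/4$, and let $e$ be a unit vector. Take a linear function $\ell$ with $\nabla^\perp\ell=e$, and a fixed $\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Set $b(x):=\big(\nabla^\perp(\zeta\ell)\big)(x/R)$. Then $\operatorname{div}b=0$, $b=e$ in $B_R$, and $b=0$ outside $B_{2R}$. Let
$$V:=b\cdot\nabla,\qquad M:=\tfrac12[\Delta,V]=\tfrac12\sum_{i,j}\partial_i\big((\partial_ib_j+\partial_jb_i)\,\partial_j\,\cdot\,\big).$$
We have $V\in\Psi^1$, $V^T=-V$, $M\in R^{-1}\Psi^2$ and $M^T=M$. The coefficients of $M$ are supported in $\{R\le|x|\le2R\}$.

Let $\Gamma_0$ be the kernel of $\Cov$ multiplied by a fixed radial cutoff, supported in $B_{1/2}$ and equal to $1$ near the origin. Then $(1-\Delta)\Gamma_0=1-\gamma$ as operators, with $\gamma\in C^\infty_c(B_{1/2})$ radial. The operator $\Gamma:=(1+\gamma)\Gamma_0$ has range at most $1$, and
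\begin{equation}\label{PARAM}
(1-\Delta)\Gamma=1-\gamma^2,
\end{equation}
where $\gamma^2$ is the convolution by $\gamma*\gamma$. In particular, $\Gamma\in\Psi^{-2}$. We define
\begin{equation}\label{DEFA}
A=A_R:=V+\Gamma M,
\end{equation}
acting on each component. Notice that $\Gamma M\in R^{-1}\Psi^0$ and that, for every $\phi$,
\begin{equation}\label{SUPP}
A\phi=e\cdot\nabla\phi\ \mbox{ in }B_{R-1},\qquad\operatorname{supp}A\phi\subset B_{3R}.
\end{equation}

We call a functional $F$ \emph{regular} if, for some disc $D$, it is a $C^1$ function of $\phi|_D\in H^{-3}(D)$, and if $F$ and its differential grow at most polynomially. Monomials are regular. So is $e^{-U_{L,\eps}-G}$, because $U_{L,\eps}$ is bounded from below. For regular $F$ we set
$$\partial_AF(\phi):=\frac{d}{dt}\Big|_{t=0}F(\phi+tA\phi).$$
This makes sense almost surely, since $\phi\in H^{-1}_{\rm loc}$ and $A\phi\in H^{-2}_{\rm loc}$, with all moments finite.

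The first step is an algebraic identity, which identifies the logarithmic derivative of $\nu_\eps$ along $A$.

\begin{lem}\label{ALG}
Let
$$Q:=-\int_{\R^2}\wick{(\gamma\phi)\cdot(\gamma M\phi)}\,dx,\qquad\beta_R:=Q+\partial_AU_{L,\eps}.$$
Then, for every regular $F$,
\begin{equation}\label{WARD}
\E_\eps[\partial_AF]=\E_\eps[F\beta_R].
\end{equation}
Moreover, $\dot\Cov:=A\Cov+\Cov A^T$ belongs to $R^{-1}\Psi^m$ for every $m\in\R$.
\end{lem}

\begin{proof}
We have $(1-\Delta)V+V^T(1-\Delta)=-[\Delta,V]=-2M$, while $(1-\Delta)\Gamma M=M-\gamma^2M$ by \eqref{PARAM}. Hence the second order terms cancel, and
$$(1-\Delta)A+A^T(1-\Delta)=-\gamma^2M-M\gamma^2=:2K .$$
Thus $\dot\Cov=2\,\Cov K\Cov$. The last assertion follows from (P1), since $\gamma\in\Psi^m$ for all $m$.

We claim that
\begin{equation}\label{GAUSS}
\E_0[\partial_AF]=\E_0[FQ]
\end{equation}
for regular $F$. Observe that $Q=\langle\phi,K\phi\rangle-\E_0\langle\phi,K\phi\rangle$. If $F=e^{i\langle\phi,f\rangle}$ for a test function $f$, Gaussian integration by parts gives
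$$\E_0[\partial_AF]=-\langle f,A\Cov f\rangle\,\E_0F,\qquad
\E_0[FQ]=-\langle\Cov f,K\Cov f\rangle\,\E_0F .$$
These agree because $\dot\Cov=2\,\Cov K\Cov$. By Fourier inversion, truncation and mollification, \eqref{GAUSS} holds for regular functions of finitely many variables $\langle\phi,f\rangle$.

For general $F$, choose an orthonormal basis of $H^3_0(D)$ made of test functions. Let $\Pi_j$ be the corresponding finite rank projections on the dual space $H^{-3}(D)$. Then \eqref{GAUSS} holds for $F\circ\Pi_j$, and it passes to the limit by dominated convergence.

By \eqref{SUPP}, $\partial_AG=0$. Applying \eqref{GAUSS} to $Fe^{-U_{L,\eps}-G}$, we obtain \eqref{WARD}.
\end{proof}

Without the correction $\Gamma M$, the role of $Q$ would be played by $-\wick{\langle\phi,M\phi\rangle}$, which has infinite variance. With it, $\beta_R$ is bounded in $L^2$, uniformly in the scale. This is the content of the next lemma, where we use that an annulus of radius $R$ in the plane has area of order $R^2$.

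\begin{lem}\label{LIO}
The functional $\beta_R$ is regular and depends only on the restriction of $\phi$ to $\{|x|>R/4\}$. Moreover,
$$\limsup_{\eps\to0}\E_\eps[\beta_R^2]\le C,$$
where $C$ depends only on $P$.
\end{lem}

\begin{proof}
We begin by differentiating a monomial whose operators have range at most $2$. Write $X_i:=(T_i\phi)(x)$. By the standard rules for Wick products (see \cite[Chapter 3]{Jan}),
\begin{align*}
\partial_A\wick{X_1\cdots X_k}&=\sum_i(T_iA\phi)(x)\,\wick{\prod_{l\ne i}X_l}\\
&=\sum_i\wick{(T_iA\phi)(x)\prod_{l\ne i}X_l}+\sum_{i<j}\kappa_{ij}(x)\,\wick{\prod_{l\ne i,j}X_l},
\end{align*}
where
\begin{equation}\label{KAPPA}
\kappa_{ij}(x):=\E_0\big[(T_iA\phi)(x)\,X_j+X_i\,(T_jA\phi)(x)\big].
\end{equation}
The function $\kappa_{ij}$ vanishes if $c_i\ne c_j$. Otherwise it is the restriction to the diagonal of the kernel of $T_i\dot\Cov T_j^T$. Now we write
$$T_iA=VT_i+T_i',\qquad T_i':=[T_i,V]+T_i\Gamma M .$$
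The operator $T_i'$ has a smooth kernel, and its range exceeds that of $T_i$ by at most $1$. Since the Wick product is multilinear, the terms containing $VT_i$ add up to $b\cdot\nabla\wick{X_1\cdots X_k}$. We multiply by $w$ and integrate by parts, using $\operatorname{div}b=0$. If $w$ is smooth near the support of $b$, we find
\begin{equation}\label{DER}
\begin{split}
\partial_AW[w;T_1,\dots,T_k]={}&-W[b\cdot\nabla w;T_1,\dots,T_k]+\sum_iW[w;T_1,\dots,T_i',\dots,T_k]\\
&+\sum_{i<j}W\big[w\kappa_{ij};(T_l)_{l\ne i,j}\big].
\end{split}
\end{equation}

Let us say that a monomial has \emph{order $s$} if $w$ is smooth and supported in $\{R/2\le|x|\le3R\}$, and if there are nonnegative integers with $s_0+\dots+s_k=s$ such that
$$|\partial^\alpha w|\le C_\alpha R^{-s_0-|\alpha|}\ \mbox{ for all }\alpha,\qquad T_i\in R^{-s_i}\Psi^0 .$$
If $T_i\in R^{-s_i}\Psi^0$, then $T_i'\in R^{-s_i-1}\Psi^0$ by (P1). Also, by Lemma~\ref{ALG}, $T_i\dot\Cov T_j^T\in R^{-s_i-s_j-1}\Psi^{-3}$. Integrating its symbol in $\xi$, we get
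\begin{equation}\label{KAPPA2}
|\partial^\alpha\kappa_{ij}|\le C_\alpha R^{-s_i-s_j-1-|\alpha|}.
\end{equation}
Therefore, if $W$ has order $s$, every term on the right of \eqref{DER} has order $s+1$.

We claim that $\beta_R$ is a linear combination, with coefficients depending only on $P$, of monomials of order $1$ whose operators have range at most $2$. Fix a smooth function $\chi$ supported in $\{1/2\le|x|\le3\}$ and equal to $1$ on $\{3/4\le|x|\le5/2\}$, and let $\chi_R:=\chi(\cdot/R)$. We may insert $\chi_R$ in the integral defining $Q$. Since $\gamma\in\Psi^0$ and $\gamma M\in R^{-1}\Psi^0$, the claim holds for $Q$.

Next, $U_{L,\eps}$ is a linear combination of monomials with $w=\mathbf 1_{B_L}$ and $T_i=\rho_\eps$. For these, the first term in \eqref{DER} vanishes. Since $\rho_\eps$ commutes with $V$ where $b$ is constant, $(T_i'\phi)(x)=0$ unless $R-2\le|x|\le2R+2$. By \eqref{KAPPA},
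$$\kappa_{ij}(x)=b\cdot\nabla\,\E_0[X_iX_j]+\E_0\big[(T_i'\phi)(x)X_j+X_i(T_j'\phi)(x)\big].$$
Here $\E_0[X_iX_j]$ is constant, so $\kappa_{ij}$ is supported in the same annulus. We may thus replace $w$ by $\chi_R$ in the remaining terms of \eqref{DER}. They have order $1$, because $T_i'\in R^{-1}\Psi^0$ and \eqref{KAPPA2} holds. This proves the claim, and with it the first assertion of the lemma.

It follows that $\partial_A\beta_R$ is a linear combination, with coefficients depending only on $P$, of monomials of order $2$. By a partition of unity, each of them is a sum of at most $CR^2$ terms of the form $CR^{-2}W_\eps$, with $W_\eps$ as in Proposition~\ref{LOCAL}. Taking $F=\beta_R$ in \eqref{WARD}, we conclude that
$$\limsup_{\eps\to0}\E_\eps[\beta_R^2]=\limsup_{\eps\to0}\E_\eps[\partial_A\beta_R]\le CR^{-2}R^2=C.\qedhere$$
\end{proof}

It remains to play many annuli against each other.

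\begin{proof}[End of the proof of Theorems~\ref{MAIN} and~\ref{QUANT}]
Write $a=|a|e$. Let $R_k:=16^{k+1}r$ for $k=1,\dots,N$, where $N$ is the largest integer with $4R_N\le L$. Since $L\ge1024\,r$, we have $N\ge1$ and $N\ge c\log(L/r)$ for an absolute constant $c>0$.

Let $j<k$. The distribution $A_{R_j}\phi$ is supported in $B_{3R_j}$, and $3R_j<R_k/4$. By Lemma~\ref{LIO}, $\partial_{A_{R_j}}\beta_{R_k}=0$. Hence \eqref{WARD} gives $\E_\eps[\beta_{R_j}\beta_{R_k}]=0$. The average $\bar\beta:=N^{-1}\sum_k\beta_{R_k}$ therefore satisfies
\begin{equation}\label{AVG}
\limsup_{\eps\to0}\E_\eps[\bar\beta^2]\le\frac CN .
\end{equation}

Let $F$ be a smooth function of finitely many variables $\langle\phi,f\rangle$ with $f\in C^\infty_c(B_r;\R^n)$. Assume that $|F|\le1$ and that its derivatives are bounded. For $0\le t\le|a|$, the functional $F_t:=F\circ\tau_{te}$ depends only on the field in $B_{2r}$. By \eqref{SUPP}, $\frac{d}{dt}F_t=\partial_{A_{R_k}}F_t$ for every $k$. Averaging \eqref{WARD} over $k$, we obtain
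$$\Big|\frac{d}{dt}\E_\eps F_t\Big|=\big|\E_\eps[F_t\,\bar\beta]\big|\le\big(\E_\eps[\bar\beta^2]\big)^{1/2}.$$
We integrate in $t$, let $\eps\to0$, and use \eqref{AVG} and the reduction made at the beginning of the section. This gives
$$\Big|\int F\circ\tau_a\,d\mu-\int F\,d\mu\Big|\le\frac{C|a|}{\sqrt N}.$$
Such functions $F$ approximate the indicator of any $E\in\F(B_r)$ in $L^1(\mu+\mu\circ\tau_a^{-1})$, and so \eqref{TV} follows.

If $\mu$ is a Gibbs measure, we can let $L\to\infty$ in \eqref{TV}. Then $\mu$ and $\mu\circ\tau_a^{-1}$ agree on $\F(B_r)$ for all $r\ge\max\{1,|a|\}$, and hence they are equal.
\end{proof}

\section{Local bounds and proof of Proposition \ref{LOCAL}}\label{BOUNDS}

We shall write the field as a free field plus a function, and show that the local energy of this function does not feel the boundary condition. For a disc $D$, let
$$\En_D(Z):=\int_D|\nabla Z|^2+|Z|^{2p}\,dx .$$
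We denote by $W^{\sigma,m}$ the Bessel potential spaces on $\R^2$. The first two lemmas are variants of standard estimates.

\begin{lem}\label{WICK}
Let $Y$ have law $\mu_0$, and let $X:=\wick{(T_1Y)\cdots(T_kY)}$, with $T_i\in\Psi^0$ as in the definition of a monomial. Then
\begin{equation}\label{COV}
\big|\E[X(x)X(y)]\big|\le C\log^k\big(2+|x-y|^{-1}\big).
\end{equation}
For every disc $D$, $0<\sigma<1$ and $2\le m\le q<\infty$, we also have
$$\E\,\|\mathbf 1_DX\|_{W^{-\sigma,m}}^q\le C .$$
The constants depend only on $k$, $\sigma$, $m$, $q$, the symbol bounds and the radius of $D$.
\end{lem}

\begin{proof}
Since $T_i\Cov T_j^T\in\Psi^{-2}$, \eqref{COV} follows from (P3) and Wick's theorem. The kernel $J$ of $(1-\Delta)^{-\sigma/2}$ is $O(|x|^{\sigma-2})$ at the origin and decays exponentially. So $J\in L^s$ for some $s>1$. The right side of \eqref{COV} belongs to $L^{s'}(D\times D)$, and H\"older's inequality gives
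$$\E\,\big|J*(\mathbf 1_DX)(z)\big|^2\le C\|J(z-\cdot)\|^2_{L^s(D)}\le Ce^{-c\operatorname{dist}(z,D)}.$$
All moments are equivalent in a fixed Wiener chaos \cite[Chapter 5]{Jan}, so the $q$-th moment obeys a similar bound. We conclude by Minkowski's inequality.
\end{proof}

\begin{lem}\label{PROD}
There is $\vartheta\in(1/2,1)$, depending only on $p$, with the following property. Let $X$ be as in Lemma~\ref{WICK}, let $D$ be a disc of radius between $1$ and $2$, and let $\eta\in C^1_c(D)$. Let $Z_1,\dots,Z_l$, with $0\le l\le2p-1$, be random elements of $H^1(D)$, not necessarily independent of $X$. Then
$$\E\Big|\int X\,\eta\,Z_1\cdots Z_l\,dx\Big|\le C\|\eta\|_{C^1}\Big(1+\sum_i\E\,\En_D(Z_i)\Big)^\vartheta .$$
\end{lem}

\begin{proof}
Let $f:=\eta Z_1\cdots Z_l$, $\mathcal N:=1+\sum_i\En_D(Z_i)$ and $m:=2p/(2p-1)\in(1,2)$. By the H\"older and Sobolev inequalities,
$$\|f\|_{L^m}\le C\|\eta\|_{C^1}\,\mathcal N^{(2p-1)/(2p)},\qquad
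\|f\|_{W^{1,m}}\le C\|\eta\|_{C^1}\,\mathcal N^{(2p-1)/2}.$$
Interpolating with $\sigma:=1/(4p^2)$, we get $\|f\|_{W^{\sigma,m}}\le C\|\eta\|_{C^1}\mathcal N^\vartheta$, where
$$\vartheta:=\frac{2p-1}{2p}\big(1+(p-1)\sigma\big)\in(1/2,1).$$
The integral is at most $\|\mathbf 1_DX\|_{W^{-\sigma,2p}}\|f\|_{W^{\sigma,m}}$. It remains to apply H\"older's inequality in the probability space, together with Lemma~\ref{WICK}.
\end{proof}

To construct the decomposition, it is convenient to truncate the interaction. Let $\lambda_\eps$ be a smooth function with $0\le\lambda_\eps'\le1$, equal to the identity on $(-\infty,1/\eps]$ and constant on $[1+1/\eps,\infty)$. Set
$$H:=\lambda_\eps(U_{L,\eps})+G,$$
and let $\tilde\nu_\eps$ be the probability measure proportional to $e^{-H}\mu_0$. We have $|e^{-\lambda_\eps(U_{L,\eps})}-e^{-U_{L,\eps}}|\le e^{-1/\eps}$. Hence, by \eqref{NELSON}, for fixed $L$ and $G$,
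\begin{equation}\label{DENS}
\sup_\eps\Big\|\frac{d\tilde\nu_\eps}{d\mu_0}\Big\|_{L^2(\mu_0)}<\infty,\qquad
\lim_{\eps\to0}\Big\|\frac{d\tilde\nu_\eps}{d\mu_0}-\frac{d\nu_\eps}{d\mu_0}\Big\|_{L^2(\mu_0)}=0 .
\end{equation}

\begin{lem}\label{COUPLE}
For each $\eps$ there are random fields $\phi$ and $Y$, with laws $\tilde\nu_\eps$ and $\mu_0$, such that $Z:=\phi-Y$ is smooth and
\begin{equation}\label{ROUGH}
\sup_\eps\E\,\|Z\|^q_{H^{3/2}(B_L)}<\infty\quad\mbox{for all }q<\infty .
\end{equation}
Moreover, for every $\theta\in C^\infty_c(B_{L-2})$,
\begin{equation}\label{ENERGY}
\begin{split}
\lim_{\eps\to0}\E\int\Big(&|\nabla(\theta Z)|^2+(\theta^2-|\nabla\theta|^2)|Z|^2\\
&+\sum_{\alpha\in\mathbb N^n}\frac{\wick{Y_\eps^\alpha}}{\alpha!}\,\theta^2\,Z\cdot\nabla\partial^\alpha P(Z)\Big)\,dx=0 .
\end{split}
\end{equation}
The bound in \eqref{ROUGH} and the rate in \eqref{ENERGY} may depend on $L$ and $G$.
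\end{lem}

\begin{proof}
The $L^2$-gradient of $H$ is
$$DH(\phi)=\lambda_\eps'(U_{L,\eps}(\phi))\;\rho_\eps*\big(\mathbf 1_{B_L}\wick{\nabla P(\phi_\eps)}\big)+DG(\phi),$$
and $DG(\phi)$ vanishes in $B_{L-1}$. By \eqref{ASS}, the integral $\int_{B_L}|\phi_\eps|^{2p}$ is bounded on the set where $\lambda_\eps'(U_{L,\eps})\neq0$. Thus, for fixed $\eps$, $DH$ is bounded in every $H^k(\R^2)$.

We first recall why $\tilde\nu_\eps$ is stationary for the Langevin dynamics. Let $\mathcal W$ be a cylindrical Wiener process on $L^2(\R^2;\R^n)$, and let $\phi_t$ be the stationary solution of $d\phi_t=(\Delta-1)\phi_t\,dt+\sqrt2\,d\mathcal W_t$. This process is reversible, with marginal $\mu_0$. Let $\mathcal L$ be its generator. For $0\le t\le T:=1+1/\eps$, set
$$\mathcal M_t:=\exp\Big(-H(\phi_0)-\frac1{\sqrt2}\int_0^t\langle DH(\phi_s),d\mathcal W_s\rangle-\frac14\int_0^t\|DH(\phi_s)\|_{L^2}^2\,ds\Big).$$
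This is a martingale, because $DH$ is bounded. We change the probability by the normalized density $\mathcal M_T$. By Girsanov's theorem, under the new probability $\phi_0$ has law $\tilde\nu_\eps$ and
$$d\phi_t=\big((\Delta-1)\phi_t-DH(\phi_t)\big)\,dt+\sqrt2\,d\widetilde{\mathcal W}_t$$
for a cylindrical Wiener process $\widetilde{\mathcal W}$. By It\^o's formula,
$$\mathcal M_t=\exp\Big(-\frac{H(\phi_0)+H(\phi_t)}2+\int_0^t\Big(\frac12\mathcal LH-\frac14\|DH\|_{L^2}^2\Big)(\phi_s)\,ds\Big),$$
which is invariant under the time reversal of $[0,t]$. Hence, under the new probability, $\phi_t$ has law $\tilde\nu_\eps$ for every $t\le T$.

Let $Y_t$ solve $dY_t=(\Delta-1)Y_t\,dt+\sqrt2\,d\widetilde{\mathcal W}_t$, with an independent initial datum of law $\mu_0$. Then $Y_t$ has law $\mu_0$, and $Z_t:=\phi_t-Y_t$ satisfies
$$Z_t=e^{t(\Delta-1)}(\phi_0-Y_0)-\int_0^te^{(t-s)(\Delta-1)}DH(\phi_s)\,ds .$$
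It is smooth for $t>0$. By \eqref{DENS} and Lemma~\ref{WICK}, all moments of $\|DH(\phi_s)\|_{H^{-1/4}}$ are bounded uniformly in $s$ and $\eps$. The norm of $e^{s(\Delta-1)}$ from $H^{-1/4}$ to $H^{3/2}$ is at most $C(1+s^{-7/8})e^{-s}$, which is integrable. For $t\ge1$, the first term has bounded moments in $H^{3/2}(B_L)$, again by \eqref{DENS}. So \eqref{ROUGH} holds for $Z_t$, uniformly in $t\in[1,T]$.

We now take $(\phi,Y):=(\phi_t,Y_t)$ at an independent time $t$, uniformly distributed in $[1,T]$. We have
\begin{align*}
-\frac12\frac{d}{dt}\int\theta^2|Z_t|^2={}&\int|\nabla(\theta Z_t)|^2+(\theta^2-|\nabla\theta|^2)|Z_t|^2\\
&+\lambda_\eps'(U_{L,\eps}(\phi_t))\int\wick{\nabla P(\rho_\eps*\phi_t)}\cdot\rho_\eps*(\theta^2Z_t).
\end{align*}
The expectation of the left side at the random time is $O(\eps)$, because $T-1=1/\eps$. In the last term we expand
$$\wick{\nabla P(\phi_\eps)}=\sum_\alpha\frac1{\alpha!}\,\wick{Y_\eps^\alpha}\,\nabla\partial^\alpha P(Z_\eps).$$
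The fields $\mathbf 1_{B_L}\wick{Y_\eps^\alpha}$ have bounded moments in $H^{-1/4}$. The space $H^{5/4}$ is an algebra, and mollification changes a function of $H^{3/2}$ by $O(\eps^{1/4})$ in $H^{5/4}$. By \eqref{ROUGH}, we may thus replace $Z_\eps$ by $Z$, and $\rho_\eps*(\theta^2Z)$ by $\theta^2Z$, with an error $O(\eps^{1/4})$ in expectation. Finally, $\lambda_\eps'(U_{L,\eps}(\phi))=1$ outside an event whose probability tends to $0$, by \eqref{NELSON} and \eqref{DENS}. By the same moment bounds, we may replace this factor by $1$. This proves \eqref{ENERGY}.
\end{proof}

The next lemma removes the dependence on $L$ and $G$. It is here that the superlinear growth of $\nabla P$ is used.

\begin{lem}\label{KO}
If $B_2(x_0)\subset B_{L-2}$, then
$$\limsup_{\eps\to0}\E\,\En_{B_1(x_0)}(Z)\le C,$$
where $C$ depends only on $P$.
\end{lem}

\begin{proof}
For $1\le r\le2$, let $\Phi(r):=1+\limsup_{\eps\to0}\E\,\En_{B_r(x_0)}(Z)$. This is finite by \eqref{ROUGH}. Given $1\le r<r'\le2$, choose $\theta\in C^\infty_c(B_{r'}(x_0))$ with $0\le\theta\le1$, $\theta=1$ in $B_r(x_0)$ and $|\nabla\theta|\le2/(r'-r)$.

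We examine the terms in \eqref{ENERGY}. For $\alpha=0$, assumption \eqref{ASS} gives $Z\cdot\nabla P(Z)\ge c|Z|^{2p}-C$. For $\alpha\ne0$, the polynomial $Z\cdot\nabla\partial^\alpha P(Z)$ has degree at most $2p-1$, so Lemma~\ref{PROD} applies with $\eta=\theta^2$. Also,
$$\E\int|\nabla\theta|^2|Z|^2\le C(r'-r)^{-2}\big(\E\,\En_{B_{r'}(x_0)}(Z)\big)^{1/p},$$
and $1/p\le1/2<\vartheta$. Altogether,
$$\Phi(r)\le C(r'-r)^{-2}\,\Phi(r')^\vartheta ,$$
where $C\ge1$ depends only on $P$. We iterate along the radii $r_j:=2-2^{-j}$ and get
$$\Phi(1)\le\Phi(2)^{\vartheta^J}\prod_{j=0}^{J-1}\big(C\,4^{j+1}\big)^{\vartheta^j}.$$
As $J\to\infty$, the first factor tends to $1$ and the product converges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{LOCAL}]
By \eqref{COV}, $W_\eps$ is bounded in $L^2(\mu_0)$. In view of \eqref{DENS}, we may replace $\nu_\eps$ by $\tilde\nu_\eps$. With the coupling of Lemma~\ref{COUPLE},
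$$W_\eps(\phi)=\sum_{I\subset\{1,\dots,k\}}\int w\;\wick{\prod_{i\in I}T_iY}\;\prod_{i\notin I}T_iZ\,dx .$$
Since $T_i$ has range at most $3$, we can cut off $Z$ outside $B_4(x_0)$ and apply (P2). This gives
$$\En_{B_1(x_0)}(T_iZ)\le C\big(1+\En_{B_5(x_0)}(Z)\big).$$
The term with $I=\emptyset$ has at most $2p$ factors, and it is bounded by $C(1+\En_{B_5(x_0)}(Z))$ by H\"older's inequality. The other terms have at most $2p-1$ factors $T_iZ$, and Lemma~\ref{PROD} applies to them. Hence
$$|\E\,W_\eps(\phi)|\le C\big(1+\E\,\En_{B_5(x_0)}(Z)\big).$$
We cover $B_5(x_0)$ by a fixed number of unit discs centered in it, and conclude by Lemma~\ref{KO}.
\end{proof}

\section{Quasi-invariant measures and extension of the main results}\label{EXT}

In stochastic quantization, Gibbs measures are often defined through their behavior under shifts of the field, see for instance \cite{AKR}. The two definitions are the following.
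\begin{itemize}
\item[(G1)] The measure $\mu$ satisfies \eqref{DLR} for every $L$.
\item[(G2)] The measure $\mu$ is absolutely continuous with respect to $\mu_0$ on each $\F(B_L)$. For every $L$, every $h\in C^\infty_c(B_L;\R^n)$ and every bounded measurable $F$,
\begin{equation}\label{SHIFT}
\int F(\phi-h)\,d\mu=\int F(\phi)\,e^{-\Lambda_h(\phi)}\,d\mu,
\end{equation}
where $\Lambda_h(\phi):=\langle\phi+\frac12h,(1-\Delta)h\rangle+U_L(\phi+h)-U_L(\phi)$.
\end{itemize}
The function $\Lambda_h$ is $\F(B_L)$-measurable up to null sets, and it does not change when $L$ increases. The equivalence below is known in various forms. We include the proof, since we impose no growth condition.

\begin{prop}\label{EQUIV}
Conditions {\rm(G1)} and {\rm(G2)} are equivalent. In particular, every probability measure satisfying {\rm(G2)} is translation invariant.
\end{prop}

\begin{proof}
By the Cameron--Martin formula, $e^{-U_L}\mu_0$ satisfies \eqref{SHIFT} for $h\in C_c^\infty(B_L;\R^n)$. If (G1) holds, then $g(\phi+h)=g(\phi)$ almost everywhere, so $g\,e^{-U_L}\mu_0$ satisfies \eqref{SHIFT} too. Thus $\mu$ satisfies \eqref{SHIFT} for $\F(B_L)$-measurable $F$. As $L$ is arbitrarily large, (G2) follows.

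Conversely, assume (G2). Write $\mu=g\,e^{-U_L}\mu_0$ on $\F(B_L)$, with $g$ measurable with respect to $\F(B_L)$. Comparing \eqref{SHIFT} for $\mu$ and for $e^{-U_L}\mu_0$, we see that $g(\phi+h)=g(\phi)$ almost everywhere, for each $h\in C^\infty_c(B_L;\R^n)$.

Choose test functions $h_j$ forming an orthonormal basis of $H^1_0(B_L;\R^n)$. Under $\mu_0$ we have $\phi=\psi+\sum_j\xi_jh_j$, where the $\xi_j:=\langle\phi,(1-\Delta)h_j\rangle$ are independent standard Gaussians, independent of $\psi$. For every $m$, the function $g$ does not depend on $\xi_1,\dots,\xi_m$. By the zero-one law, it is a function of $\psi$.

Finally, for a test function $f$ we have $\langle\psi,f\rangle=\langle\phi,\tilde f\rangle$, where $\tilde f:=f-\sum_j\langle h_j,f\rangle(1-\Delta)h_j\in H^{-1}$ vanishes in $B_L$. So $\tilde f$ is a limit in $H^{-1}$ of test functions supported in any given neighborhood of $\R^2\setminus B_L$. Hence $g$ depends only on the field outside $B_L$, and (G1) holds.
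\end{proof}

A \emph{tail event} is an event which belongs to $\F(\{|x|>L\})$ for every $L$. A Gibbs measure is \emph{pure} if every tail event has probability $0$ or $1$. In general, an invariant state could be an average of pure states which are not invariant, as happens for a crystal. Theorem~\ref{MAIN} excludes this.

\begin{cor}
Let $\mu$ be a Gibbs measure. Then $\mu(E\,\triangle\,\tau_aE)=0$ for every tail event $E$ and every $a\in\R^2$. Consequently, $\mu$ is ergodic under translations if and only if it is pure, and in that case it is mixing.
\end{cor}

\begin{proof}
We may assume that $\mu(E)>0$. The indicator of $E$ is invariant under compactly supported shifts, so $\mu(\,\cdot\,|E)$ satisfies (G2). By Proposition~\ref{EQUIV}, this measure is translation invariant, whence $\mu(\tau_aE\,|\,E)=1$. Since $\mu(\tau_aE)=\mu(E)$, the first assertion follows. In particular, ergodic Gibbs measures are pure.

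Conversely, let $\mu$ be pure, and let $E_1,E_2\in\F(B_r)$. For $|a|>L+r$, the event $\tau_aE_2$ belongs to $\F(\{|x|>L\})$. Therefore
$$\big|\mu(E_1\cap\tau_aE_2)-\mu(E_1)\mu(E_2)\big|\le\int\big|\mu\big(E_1\,\big|\,\F(\{|x|>L\})\big)-\mu(E_1)\big|\,d\mu .$$
The right side tends to $0$ as $L\to\infty$, by the backward martingale theorem. Thus $\mu$ is mixing, and hence ergodic.
\end{proof}

\end{document}
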